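# The four-thirds law for the least favorable prior of a bounded normal mean

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the least favorable prior for estimating a normal mean in $[-A,A]$ under squared error has $(0.400244\ldots+o(1))A^{4/3}$ atoms. The best previous lower bound was of order $A\sqrt{\log A}$. We also find the asymptotic gaps and masses, and extend the Bickel–Levit expansion of the minimax risk by two orders.

## 1. Introduction

Observe $Y\sim N(\theta,1)$ with $|\theta|\le A$, and let
$$\rho(A)=\inf_\delta\sup_{|\theta|\le A}E_\theta(\delta(Y)-\theta)^2 .$$
There is a unique least favorable prior $\mu$. It is symmetric and has finitely many atoms, say $K(A)$. The risk $r(\theta)$ of its Bayes rule is at most $\rho(A)$ on $[-A,A]$, with equality at the atoms [7, 11, 15].

**Previous results.** Casella and Strawderman [7] found $\mu$ for small $A$. Bickel [5] and Levit [12] proved $\rho(A)=1-\pi^2/A^2+o(A^{-2})$, and Bickel showed that the rescaled prior converges weakly to the density $\cos^2(\pi x/2)$.

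The problem of bounding $K(A)$ is raised in [14]. The best result I know is $K(A)\ge cA\sqrt{\log A}$, due to Barletta and Dytso [3], who also show that all masses are $O(1/A)$. I know of no previous subquadratic upper bound.

The analogous question for the capacity-achieving input of the peak-limited Gaussian channel was settled recently. Abbott and Machta [1] predicted $A^{4/3}$ atoms. Firdaus, Barletta and Dytso [10] proved a lower bound of that order. Fan, Zou, Gao and Wang [9] and Li [13] found the exact asymptotics. Those proofs use the fact that the optimality condition involves $\log f$, a monotone function of the output density $f$. In the estimation problem it involves a nonlinear second-order differential expression in $f$, and $f$ is not asymptotically flat.

**New results.**

**Theorem 1.** As $A\to\infty$,
$$K(A)\sim \frac{3}{4\pi}\Big(\frac{3\pi}{2}\Big)^{1/3}A^{4/3}.$$
The empirical distribution of the atoms, divided by $A$, converges to the density $\frac23(1-|x|)^{1/3}$ on $[-1,1]$. Let $\theta=\theta(A)$ be an atom with $s=A-|\theta|\to\infty$ and $|\theta|/A^{1/3}\to\infty$. Then both adjacent gaps are asymptotic to $g=2\pi(3\pi s/2)^{-1/3}$, and
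$$\mu(\{\theta\})\sim \frac gA\cos^2\frac{\pi\theta}{2A}.$$

**Theorem 2.** There are absolute constants $\alpha>0$ and $C$ such that
$$\rho(A)=1-\frac{\pi^2}{(A+\alpha)^2}+O\big(A^{-5}(\log A)^C\big).$$

**Theorem 3.** For every $A>0$, $r$ equals $\rho(A)$ only at the atoms and possibly at $0$. Moreover $r'(\pm A)\ne0$, and $r''<0$ at every nonzero interior atom. As $A$ varies, atoms can appear, disappear, split or merge only at the origin.

The constant in Theorem 1 turns out to be the same as in the capacity problem. The constant $\alpha$ is characterized in Section 7, but not in closed form.

**Method.** The starting point is the observation of van Es and Uh [8] that Gaussian deconvolution is dominated by a single frequency. By Laplace's method, the deconvolved object is a pure cosine wave with an explicit amplitude, and its fast phase decouples from all slow variables.

We apply this principle to $r-\rho$. Deconvolving it twice leads back to the prior. At each stage we find a single wave with a slowly varying holomorphic envelope, and the atoms sit at the crests of the last wave. A new nonlinear zero-counting lemma forces the wave to slip by exactly half a period between the prior and the risk. This gives the law $(\omega^3)'=3\pi/2$ for the local frequency $\omega$.

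In the capacity problem, a $2K$ zero count appears in [4], a two-stage heat flow with a half-period shift in [13], and supporting slopes and a half-line limit in [9]. We use no theorem from those papers.

## 2. Preliminaries

From now on the parameter interval is $[0,2A]$, with centre $A$. Let $\theta_1<\dots<\theta_K$ be the atoms and $p_j$ their masses. Both endpoints are atoms, since otherwise a small translate of $\mu$ would also be least favorable.

Let $\phi_t$ be the $N(0,t)$ density and $\phi=\phi_1$. Put
$$f_t=\phi_t*\mu,\quad f=f_1,\quad \ell=\log f,\quad \kappa=\sqrt{1-\rho},$$
$$Q=2\ell''+\ell'^2+\kappa^2,\qquad u=\phi*Q .$$
The Bayes rule is $y+\ell'(y)$. It is increasing and takes values in $[0,2A]$. Brown's identity gives $\kappa^2=\int f'^2/f$, and Stein's identity gives $u=r-\rho$. Thus
$$u\le0\ \text{ on }[0,2A],\qquad u(\theta_j)=0 .\tag{1}$$
In particular, interior atoms are multiple zeros of the entire function $u$. Write $d(x)=\operatorname{dist}(x,[0,2A])$.

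**Lemma 1.**

(a) $0<\kappa\le\pi/A$.

(b) We have $d\le|\ell'|\le d+\sqrt2$, $Q\ge d^2-2$ and $\mu([x,x+1])\le Cf(x)$. If $x\in[0,2A]$, then $f(x+y)\le f(x)e^{\sqrt2|y|}$. If $A\ge1$, then $|\ell^{(j+1)}|+|Q^{(j)}|\le C_je^{C_jd}$ for $j\ge0$.

(c) $Q(x)\to0$ as $\min(x,2A-x)\to\infty$.

(d) If $|Q|\le\epsilon$ on $[x-L,x+L]$, then $|\ell'(x)|\le\max(\sqrt{2\epsilon},4/L)$.

*Proof.* (a) The $\cos^2$ prior has Fisher information $\pi^2/A^2$, and convolution decreases Fisher information.

(b) Monotonicity of the Bayes rule gives $\frac12\ell'(x)^2\le r(x)\le1$ on $[0,2A]$. It also gives $\ell''\ge-1$ and, together with the range of the rule, the bounds on $\ell'$ outside the interval. There $f$ decreases with $d$. The bound on $\mu$ is immediate. For the derivatives use $|\phi^{(j)}(x)|\le C_j(\phi(x-1)+\phi(x+1))$.

(c) Recentre the Bayes rules at $x$. By (b), a subsequence converges in $C^\infty_{\rm loc}$. By Fatou's lemma, the limit has risk at most $1$ on all of $\mathbb R$. Since $Y$ is admissible [6] and the loss is strictly convex, the limit is the identity. Hence $\ell'(x),\ell''(x)\to0$, and $\kappa\to0$ by (a).

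(d) Where $\ell'^2\ge2\epsilon$ we have $\ell''\le-\ell'^2/4$. This forces blow-up within distance $4/|\ell'(x)|$ on one side of $x$. ∎

**Half-line limits.** Multiplying $\mu$ by a constant, with $\kappa$ fixed, does not change $Q$. Normalize by $f(0)=1$. By (b), every sequence $A\to\infty$ has a subsequence along which $\mu\to\mu_\infty$ vaguely, $f$ and $Q$ converge in $C^\infty_{\rm loc}$, and $u$ converges locally uniformly in $\mathbb C$.

The limits $f_\infty,Q_\infty,u_\infty$ satisfy (1), (b) and (d), with $\kappa=0$ and the interval $[0,\infty)$. Both $Q_\infty$ and $u_\infty$ are analytic. Neither vanishes identically, since both are at least $d^2-2$.

## 3. A nonlinear zero count

For $0<t\le1$ put $\sigma=(e^{\kappa^2(1-t)}-1)/\kappa^2$. For $p>0$ and $q\in\mathbb R$, let $\Psi(t,p,q)$ be the positive root of
$$\sigma\Psi^2+2p\Psi=\kappa^2p^2+q^2.\tag{2}$$
With $J=p+\sigma\Psi=\sqrt{p^2+\sigma(\kappa^2p^2+q^2)}$, we have
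$$\Psi_p=(\kappa^2p-\Psi)/J,\qquad \Psi_q=q/J.\tag{3}$$
Define
$$H_t=\begin{cases}f_t''+\kappa^2f_t-\Psi(t,f_t,f_t'),&0<t\le1,\\ \phi_{t-1}*Q,&1<t\le2.\end{cases}$$
Then $H_2=u$. Also $H_1=fQ/2$ has the same signs, zeros and multiplicities as $H_{1+}=Q$.

The first expression is designed to vanish when $f_t$ is replaced by a heat solution $a(1+e^{\kappa^2(1-t)/2}\cos\kappa(x-c))$ with $a>0$, wherever that solution is positive. Indeed, (2) then gives $\Psi=\kappa^2a$.

**Lemma 2.** The function $u$ has at most $2K$ real zeros, counted with multiplicity. Let $\gamma:[0,2]\to\mathbb R$ be continuous, with $\gamma(0)=\theta_j$, $\theta_{j+1}\le A$, and $H_t(\gamma(t))<0$ for $0<t\le2$. Then $\theta_j<\gamma(2)<\theta_{j+1}$.

*Proof.* *A linear equation.* For $t\le1$, drop the subscript $t$ and differentiate (2) along $(p,q)=(f,f')$. Using $\partial_t\sigma=-(1+\kappa^2\sigma)$, we get
$$J\Psi'=f'H,\qquad 2J\,\partial_t\Psi=(1+\kappa^2\sigma)\Psi^2+f''(\kappa^2f-\Psi)+f'f'''.$$
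Equation (2) also gives $(1+\kappa^2\sigma)\Psi^2-\kappa^2f'^2=(f''-H)^2$. Differentiating the first identity and subtracting yields
$$J(2\partial_t\Psi-\Psi'')=H^2-2f''H+2f'\Psi'+\sigma\Psi'^2 .$$
The right side is $H$ times an analytic function. So $\partial_tH=\frac12H''+cH$ with $c$ analytic. For $t>1$ this holds with $c=0$.

*Large $|x|$.* For $t\le 1$, the bound $\Psi\le(\kappa^2p^2+q^2)/2p$ gives $H_t/f_t\ge d^2/(2t^2)-1/t$. For $t>1$ we have $H_t\ge d^2-2$. So the zeros stay in a bounded set.

*Small $t$.* Let $S^2$ be the posterior mean of $(x-\theta)^2/t$ at noise variance $t$. Then $tf_t''/f_t=S^2-1$ and $|f_t'/f_t|\le S/\sqrt t$. Since $\sigma\Psi^2\le\kappa^2p^2+q^2$,
$$tH_t/f_t=S^2-1+O(\sqrt t\,S+t).$$
This is positive at distance at least $2\sqrt t$ from the atoms. For $x=\theta_j+\xi\sqrt t$ with $|\xi|\le2$, it tends to $\xi^2-1$ in $C^1$, by (3). So for small $t$ there are exactly $2K$ zeros, all simple, and $H_t<0$ on just one short interval around each atom.

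*Counting.* We use Sturm's theorem for such equations [2]. A zero of order $m$ at time $t_0$ comes from $m$ simple zeros just before $t_0$. Just after $t_0$ it leaves one simple zero if $m$ is odd, and none if $m$ is even.

Hence the number $N(t)$ of zeros, with multiplicity, is nonincreasing. Together with (1), this gives
$$2K-2\le N(2)\le N(t)\le2K.$$
By symmetry, a multiple zero away from the centre at a time $t<2$ would cost four zeros. So the first $K-1$ zeros $z_1(t)<\dots<z_{K-1}(t)$ are simple, lie left of the centre, and are continuous on $(0,2)$.

Interior zeros of $u$ have even order, and the total order of its zeros in $(-\infty,0]$ is odd. Any off-centre multiplicity beyond that forced by (1) would therefore give $N(2)\ge2K+2$. So, up to the centre, the zeros of $u$ with multiplicity are $\theta_1,\theta_2,\theta_2,\theta_3,\theta_3,\dots$.

The path $\gamma$ is trapped between $z_{2j-1}$ and $z_{2j}$. As $t\to2$ these tend to $\theta_j$ and $\theta_{j+1}$. ∎

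**Proof of Theorem 3.** The statements about $r$ were just proved. By uniqueness, $\mu$ is weakly continuous in $A$, so $r$ is continuous in $C^2_{\rm loc}$. Now perturb $A$ slightly. A small neighbourhood of each off-centre atom contains an atom, by weak continuity. It contains only one, because $r''<0$ or $r'\ne0$ there. Outside these neighbourhoods and a neighbourhood of the centre, $r<\rho$. ∎

## 4. The boundary layer cannot decay too fast

**Lemma 3.** For a half-line limit, there is no $\epsilon>0$ such that $Q_\infty(y)=O(\exp(-y^{1+\epsilon}))$ as $y\to+\infty$.

*Proof.* Suppose there is, and drop the subscript. Since $Q''$ is bounded on $[0,\infty)$, interpolation gives similar decay for $Q'$.

The function $\psi=\sqrt f$ solves $\psi''=Q\psi/4$, and $e^{-y}\le\psi\le e^y$ for $y\ge0$. Hence
$$\psi(y)=\psi_0(y)+\tfrac14\int_y^\infty(x-y)Q(x)\psi(x)\,dx$$
with $\psi_0$ affine and nonzero. So $c\le f\le C(1+y^2)$ on $[0,\infty)$. Put $h=\psi_0^2-\psi_0'^2$, $\nu=\mu-h\,dx$ and $v=\phi*\nu=f-\psi_0^2$. Note that $h\ge c>0$ far to the right.

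Let $b\to\infty$, and let $\lesssim$ hide factors polynomial in $b$. Put $M=\sup_y e^{by}|Q(y)|$. Since $Q$ is analytic and nonzero, $(\log M)/b\to\infty$. The assumed decay makes the range $y\ge b^C$ negligible, so
$$\int(1+|y|)^3e^{by}|Q|\,dy\lesssim M,\qquad \sup_ye^{by}|v(y)|\lesssim M .$$
Since $u$ vanishes on the support of $\mu$,
$$-\int e^{2bx}uh\,dx=\int e^{2bx}u\,d\nu=\int e^{by}Q(y)\,e^{b(y+2b)}v(y+2b)\,dy\lesssim M^2 .$$
Now $u\le0$ on $[0,\infty)$, and a fixed left half-line contributes at most $e^{Cb}\le M$. Therefore $\int e^{2bx}|u|\,dx\lesssim M^2$.

Let $W=\phi*(e^{2b\,\cdot}Q)$. Then $W(x)=e^{2bx+2b^2}u(x+2b)$, so $\|W\|_1\lesssim e^{-2b^2}M^2$. We also have $|\widehat W(\xi)|\le e^{b^C-\xi^2/2}$, and $|W^{(j)}(x)|\le e^{b^C-x}$ for $j\le4$. Fourier inversion, split at a frequency polynomial in $b$, gives $\|W^{(j)}\|_\infty\lesssim e^{-2b^2}M^2+1$. As $\mu$ has polynomial growth,
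$$\int e^{2by}Q'f'''\,dy=-\int(W''''-2bW''')\,d\mu\lesssim e^{-2b^2}M^2+1 .$$

For a lower bound, use the identity $2f'''=f(Q'+2\ell'Q)$. The range $y<0$ contributes $O(1)$. On $[0,\infty)$ the weight $w=e^{2by}f$ satisfies $w'\ge bw$. Integration by parts gives $\|Q\|\le(2/b)\|Q'\|$ in $L^2([0,\infty),w)$. So the range $y>0$ contributes at least $\frac14\|Q'\|^2$. Finally,
$$cM^2\le\sup_{y\ge0} wQ^2\le2\|Q\|\|Q'\|\le\|Q'\|^2.$$
Thus $M^2\lesssim e^{-2b^2}M^2+1$, which is false for large $b$. ∎

## 5. The single-frequency structure

Define
$$P(x)=\big(2\log^+(1/|Q(x)|)\big)^{3/2}\in[0,\infty].$$
Smoothing by $\phi$ damps the frequency $\Omega$ by $e^{-\Omega^2/2}$. So the lower envelope of $P$ should be the cube of the local frequency.

A *contact sequence* is a sequence of quadruples $(A,s,k,\eta)$ with the following properties, where $\Omega=P(s)^{1/3}<\infty$ and $\Delta=\Omega^{3/2}$:

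- $\Omega\to\infty$, $\ \Delta\le s\le A$, $\ |k|\le\Omega^{11/10}$ and $0\le\eta\le1$;
- $X_c=\lim(A-s)/\Omega\in[0,\infty]$ exists;
- for a fixed $C$,
$$P(s+x)\ge\Omega^3+3kx-\eta x^2/\Omega-C\Omega\qquad(|x|\le\Delta).\tag{4}$$

**Proposition 4.** Along a contact sequence the following hold.

(i) $k$ is bounded.

(ii) If $\eta\to0$, then $\liminf k\ge\pi/2$. If also $X_c=\infty$, then $k\to\pi/2$.

(iii) For fixed $T$, the interval $[s-T\Omega,s+T\Omega]$ contains $O(\Omega^2)$ atoms. If $X_c=\infty$, then uniformly, the gaps meeting this interval are $\sim2\pi/\Omega$ and the atoms in it satisfy $p_j\sim2\pi f(\theta_j)/\Omega$.

The proof occupies the rest of this section. We may pass to subsequences freely.

### Step 0. A model wave

Move $s$ to the origin and scale $\mu$ so that $f(0)=1$. This preserves the sign of $H_t$. Put $b=k/\Omega$, and let $\omega$ be the large root of $\omega^2e^{-\omega^2/2+b^2/6}=e^{-\Omega^2/2}$. Then $\omega/\Omega=1+O(\Omega^{-9/5})$. We now write $k$ for $b\omega$, which changes it by $o(1)$.

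Write $z=x+iy$, $X=x/\omega$, $R=\omega^{1/10}$, $D=R\omega$ and $g^*(z)=\overline{g(\bar z)}$. For $0\le t\le2$ define
$$e_t(z)=\exp\Big\{i\omega z-\frac{t\omega^2}2+\frac{ikZ^2}2-b^2\Big(\frac{iZ^3}3+\frac{tZ^2}2\Big)\Big\},\qquad Z=Z_t(z)=\frac z\omega+it,$$
and put $m_t(z)=|e_t(x-i|y|)|$. For $z=O(D)$ we have
$$e_t'/e_t=i\omega+O(\omega^{1/5}),\qquad \log m_t=\omega|y|-t\omega^2/2+o(\omega^2).$$
On the real axis, with $\vartheta(x)=\omega x+kX^2/2-b^2X^3/3$,
$$\log|e_t|=-\frac{t\omega^2}2-tbx+b^2\Big(\frac{tX^2}2+\frac{t^3}6\Big),\qquad\arg e_t=\vartheta(x)-\frac{kt^2}2 .\tag{5}$$
Put $\beta(z)=\exp\{-\omega^2-2bz+b^2(z^2/\omega^2+4/3)\}$. Then
$$e_0e_0^*=1,\qquad e_2=e^{-2ik}\beta e_0 .\tag{6}$$
Expanding the $2/3$ power of (4) to second order gives
$$|Q(x)|\le C\omega^2|e_1(x)|e^{\eta X^2}\quad(|X|\le3R),\qquad|Q(0)|=\omega^2|e_1(0)|.\tag{7}$$

All our Laplace evaluations use one identity. Let $t,t'\in[0,2]$ and $\tau=t'-t\ne0$. Define the *saddle* $z_*=z+i\tau(\omega+bZ_{t'}(z))$. For $z=O(D)$ and $w=z_*+\zeta=O(D)$,
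$$e_t(w)\,e^{-(w-z)^2/2\tau}=e_{t'}(z)\exp\Big\{-\frac{\zeta^2}{2\tau}+O(\omega^{-2/5})(1+|\zeta|^2)\Big\}.\tag{8}$$
To check this, put $Z=Z_{t'}(z)$, so that $Z_t(w)=Z+(i\tau bZ+\zeta)/\omega$. Up to the stated error, this shift changes the cubic polynomial in the exponent by $ibZ(i\tau bZ+\zeta)$. The terms linear in $\zeta$ then cancel. The constant terms add up to $-\tau\omega^2/2-\tau b^2Z^2/2$, as required.

### Step 1. Linearization

By (4) and Lemma 1, $\kappa=O(1/\Delta)$, and $\ell'=O(1/\Delta)$ on $|x|\le\Delta/2$. In particular $f=1+O(D/\Delta)$ on $|x|\le3D$.

The function $\psi=\sqrt f$ solves $4\psi''+\kappa^2\psi=Q\psi$. The majorant in (7) is log-convex. Let $x_0$ minimize it on $[-3D,3D]$, and let $\bar\psi$ solve $4\bar\psi''+\kappa^2\bar\psi=0$ with the Cauchy data of $\psi$ at $x_0$. Put
$$\bar f=\bar\psi^2,\qquad \bar f_t=\bar f-\kappa^{-2}\big(e^{\kappa^2(1-t)/2}-1\big)\bar f'',\qquad h=\bar f_0 .$$
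Then $\bar f_t$ belongs to the family described before Lemma 2. For $z=O(D)$ we have $\bar f_t=1+O(D/\Delta)$, $\bar f_t'=O(\Delta^{-1})$ and $\bar f_t''=O(\Delta^{-2})$.

Put $\nu=\mu-h\,dx$, $v_t=\phi_t*\nu=f_t-\bar f_t$ and $v=v_1$. Since $|\phi(x+iy)|=e^{y^2/2}\phi(x)$, Lemma 1 gives
$$|v^{(j)}(z)|\le C(1+|y|)^je^{y^2/2},\qquad|u(z)|\le Ce^{y^2/2}\qquad(|X|\le3R).\tag{9}$$

Let $\omega'=\omega-\sqrt\omega$. We claim that for $|X|\le2R$, $|y|\le\omega'$ and $j=0,1,2$,
$$|v^{(j)}|\le CD^{2-j}\omega^2m_1e^{X^2},\qquad\text{and}\qquad|v|\le Cm_1e^{X^2}\ \text{ if }|y|\ge1 .\tag{10}$$
On $[-3D,3D]$ the first bound follows from (7) by variation of constants, because the majorant increases away from $x_0$. On the line $y=-\omega-bX$ it follows from (9), because there $|e_1|=e^{y^2/2+o(1)}$.

Now apply the maximum principle to
$$\log|v^{(j)}/(D^{2-j}\omega^2e_1)|-\operatorname{Re}(z/\omega)^2$$
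between these two lines, for $|X|\le3R$. On the short sides this function is at most $C\omega^2$. Seen from $|X|\le2R$, those sides have harmonic measure $O(e^{-R})$. This proves the first bound for $y\le0$, and symmetry gives it for $y\ge0$. Integrating $v''$ twice vertically gives the second.

For $|X|\le2R$ and $|y|\le\omega/3$, (10) makes $v,v',v''$ exponentially small. The expression $2f''/f-f'^2/f^2+\kappa^2$ vanishes for $\bar f$. So $Q$ is holomorphic in this region, and
$$Q=2v''+O\big((D/\Delta)\,\omega^2m_1e^{X^2}\big).\tag{11}$$

### Step 2. Smoothing and deconvolution

Let $|X|\le R$. In $u(z)=\int Q(w)\phi(z-w)\,dw$, push the segment $[-2D,2D]$ down to height about $-\omega/4$. For $y\le-5\omega/4$, the rest of the contour contributes at most $e^{y^2/2-D^2/3}$. Choosing the height of the saddle and using (8), (10) and (11), we get
$$|u|\le C\omega^2m_2e^{2X^2}\qquad(|y|=5\omega/4).\tag{12}$$
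Choosing the height $-\omega/4$ gives, for $|y|\ge5\omega/4$,
$$|u|\le\exp\{\omega|y|-\omega^2+\tfrac12(|y|-5\omega/4)^2+o(\omega^2)\}+e^{y^2/2-D^2/3}.\tag{13}$$

For $y>0$ define the one-sided deconvolution
$$F(z)=\int_0^\infty v(z-i\xi)\phi(\xi)\,d\xi=\frac1{2\pi i}\int\frac{e^{-(\theta-z)^2/2}}{\theta-z}\,\nu(d\theta).\tag{14}$$
The second form shows that $2\operatorname{Re}F(\cdot+i0)=\nu$. It also shows that $F$ extends meromorphically to $\mathbb C$, with $F+F^*=-h$. Its poles are the atoms. They are simple, with residues $ip_j/2\pi$.

Fix $\delta>0$, and let $y=a\omega$ with $\delta\le a\le1/5$. The first integral in (14) equals $i(2\pi)^{-1/2}\int v(w)e^{(w-z)^2/2}dw$. Take a path that runs horizontally from $z$ for a distance $O(|b|)$, and then straight down through the saddle for $t=1$, $t'=0$.

- By (10), the part with $\operatorname{Im}w\ge-1$ is at most $e^{(a-1/2+o(1))\omega^2}$.
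- By (9), the part with $\operatorname{Im}w\le-\omega'$ is at most $e^{(-a-a^2/2+o(1))\omega^2}$.

Both are $O(e^{-c\omega^2}|e_0(z)|)$. On the remaining part, (8) and (10) apply. Hence
$$|F(z)|\le C_\delta|e_0(z)|e^{2X^2}\qquad(|X|\le R,\ \delta\omega\le y\le\omega/5).\tag{15}$$

### Step 3. Using the double zeros

Put
$$B=-uFF^*=uF(F+h).$$
By (1), $B$ is holomorphic for $|X|\le2R$ and nonnegative on the real axis. There $|F|\ge h/2$, so $|u|\le5B$.

For $y>0$, (14) gives $|F|\le Ce^{y^2/2}/y$. The submean inequality for $\log|B|$ therefore gives the crude bound $\log|B|\le C\omega^2$ for $|X|\le R$, $|y|\le\omega/5$.

Let $M\ge1$ be minimal such that $\log|u/(\omega^2\beta)|\le M\cosh(X/10)$ on $[-D,D]$. On the rectangle $|X|\le R$, $-5\omega/4\le y\le0$, put $a=|y|/\omega$. Then
$$\log\Big|\frac u{\omega^2e_2}\Big|\le\cosh\frac X{10}\cdot\frac{M\sin(1/8-a/10)+C\sin(a/10)}{\sin(1/8)} .$$
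Indeed, the right side is harmonic. It dominates on the horizontal sides by (12), and on the vertical sides by (9), since $\cosh(R/10)\gg\omega^2$.

Take $a=1/5$ and use (6), (15) and symmetry. This gives
$$\log|B/(\omega^2\beta)|\le(0.85M+C)\cosh(X/10)\qquad(|y|=\omega/5).$$
Comparison with $\cosh(X/10)\cos(y/10\omega)$ extends this to $|y|\le\omega/5$, with $0.9$ in place of $0.85$. Since $|u|\le5B$ on the real axis, $M\le0.9M+C$. So $M$ is bounded. With $\Gamma(X)=\exp(C\cosh(X/10))$, we obtain
$$|u|\le\omega^2m_2\Gamma\quad(|y|\le5\omega/4),\qquad|B|\le\omega^2|\beta|\Gamma\quad(|y|\le\omega/5).\tag{16}$$

### Step 4. The envelope

From now on $X$ stays bounded. Take $(g,t_0)=(v^{(j)},1)$ with $\delta\le t<1$, or $(g,t_0)=(u,2)$ with $1<t<2$. Then $v_t^{(j)}(x)$, respectively $H_t(x)$, equals the deconvolution integral
$$\int g(x+iy)\phi_{t_0-t}(y)\,dy .$$
Move it to the vertical line through the saddle $z_*$ for passing from time $t_0$ to time $t$. By (9) and (13), the part with $|y|\ge\omega'$, respectively $|y|\ge5\omega/4$, is $O(e^{-c\omega^2}|e_t(x)|)$.

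For $g=u$ this requires $t\ge1+e^{-\omega^2}$, in order to integrate the last term of (13). The resulting asymptotics extend to the remaining times, and to $H_{1+}=Q$, because $\partial_tH_t$ is bounded.

On the rest of the line, (8) and its mirror image give the following rule.

> **(L)** A term $O(m_{t_0})$ in $g$ contributes $O(|e_t(x)|)$. Up to $o(|e_t(x)|)$, its contribution comes from within $\sqrt\omega$ of $z_*$ and $\bar z_*$. A term equal to $(c+o(1))e_{t_0}$ near $z_*$ contributes $(c+o(1))e_t(x)$ from there.

By (16) and Montel's theorem, we may assume that
$$-u(z)/(2\omega^2e_2(z))\to E(Z),\qquad Z=Z_2(z),\quad 3/4<\operatorname{Im}Z<2,$$
locally uniformly, with $E$ holomorphic. Put $W_t(z)=e_t(z)E(Z_t(z))$. Rule (L) gives
$$Q(x)=-4\omega^2\big(\operatorname{Re}W_1(x)+o(|e_1(x)|)\big).\tag{17}$$
By (7), $E(i)\ne0$.

The function $(v''/\omega^2+W_1+W_1^*)/e_1$ is holomorphic and bounded for $-\omega/5\le y\le0$. It tends to zero on $y=0$, by (11) and (17). By the two-constants theorem it tends to zero for $-\omega/6\le y\le0$, uniformly up to the real axis. By symmetry,
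$$-v''/\omega^2=W_1+W_1^*+o(m_1)\qquad(|y|\le\omega/6).\tag{18}$$

By (10) and Vitali's theorem, $-v''/(\omega^2e_1)$ converges on all of $0<\operatorname{Im}Z_1<1$. This extends $E$ to $0<\operatorname{Im}Z<2$, with $|E|\le\Gamma$ after enlarging $C$.

The ratio $v/e_1$ is locally bounded on $0<\operatorname{Im}Z_1<1$. Differentiating $v=(v/e_1)e_1$ twice shows that $v/e_1\to E$ there too. The saddle evaluation in Step 2 now gives
$$F/e_0\to E\qquad(0<\operatorname{Im}Z_0<1/5).$$

### Step 5. A functional equation and the lattice

In this step $Z=z/\omega$. By (16) we may assume that $B/(2\omega^2\beta)\to G(Z)$ on $|\operatorname{Im}Z|<1/5$, and that $e^{2ik}\to\varsigma$. Then $G\ge0$ on $\mathbb R$. By (6),
$$G(Z)=-\varsigma E(Z)E^*(Z-2i)\qquad(0<\operatorname{Im}Z<1/5).\tag{19}$$
In particular $G\not\equiv0$.

Put $\Theta=-F/F^*=F/(F+h)$. It has modulus one on the real axis, and
$$F=\frac{h\Theta}{1-\Theta},\qquad\Theta+\Theta^{-1}-2=\frac{h^2u}B .\tag{20}$$
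Take a real $X_0$ with $G(X_0)>0$, and a small disc about $X_0$ in the $Z$-plane. By (16) and (20), $\Theta$ has no zeros or poles in the disc, and $|1/\Theta|\le C/|e_0|$ in its upper half.

Thus $\log|\Theta/e_0|$ is harmonic and vanishes on the diameter. In the upper half-disc it is bounded below and converges to $\log|E|$. Harnack's inequality up to the diameter, followed by reflection, shows that it is locally bounded in the disc.

Hence $\Theta/e_0$ converges in the whole disc. This extends $E$, with $|E|=1$ on the diameter. By (20) the atoms are the points where $\Theta=1$, and $\Theta'/\Theta\sim i\omega$. Computing the residues of $F$, we find that uniformly near $X_0$,
$$\theta_{j+1}-\theta_j\sim2\pi/\omega,\qquad p_j\sim2\pi/\omega .\tag{21}$$

At a real zero of $G$, (19) and reflection show that $E$ has at worst a pole. Since $|E|=1$ at nearby real points, the singularity is removable. Reflecting (19) now gives, near the real axis,
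$$E(Z+2i)=-\varsigma\,G(Z)E(Z).\tag{22}$$
So $E$ is holomorphic on a neighbourhood of the closed strip $0\le\operatorname{Im}Z\le2$, and $|E|=1$ on $\mathbb R$. Finally, (6), (20) and (22) give, in the disc about $X_0$,
$$-u/(2\omega^2)=W_2+W_2^*+2\beta G+o(m_2).\tag{23}$$

### Step 6. Following a crest

Choose $X_0<X_c$ such that $E$ has no zero on $X_0+i[0,2]$. This excludes only a discrete set, and it implies $G(X_0)>0$. Let $\Lambda(t)$ be the continuous change of $\arg E$ from $X_0$ to $X_0+it$.

Let $\theta_j$ be an atom nearest to $\omega X_0$. Define $\gamma$ by
$$\vartheta(\gamma(t))=\vartheta(\theta_j)+kt^2/2-\Lambda(t).$$
Then $\gamma(0)=\theta_j$ and $\gamma(t)=\theta_j+O(1+|b|)$. Since $\Theta(\theta_j)=1$, (5) shows that $\arg W_t(\gamma(t))\to0$ modulo $2\pi$, uniformly in $t$. Hence $\operatorname{Re}W_t\ge c|e_t|$ along $\gamma$.

We claim that eventually $H_t(\gamma(t))<0$ for all $0<t\le2$. It suffices to check this along sequences of times of four kinds. Write $x=\gamma(t)$.

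*Case 1: $1<t\le2$.* If $t$ stays away from $2$, rule (L) gives $H_t=-4\omega^2(\operatorname{Re}W_t+o(|e_t|))$.

If $t\to2$, apply (L) to (23). On the line of integration, $\beta(z)=\beta(x)e^{-2b(z-x)+o(1)(1+y^2)}$. The integral of $e^{-2b(z-x)}$ against the kernel is $e^{-2b^2(2-t)}$, and the corresponding integral of absolute values is at most $1$. So the term $2\beta G$ contributes a positive number plus $o(\beta(x))$. As $\beta(x)\le|e_t(x)|$, we get $H_t\le-4\omega^2(\operatorname{Re}W_t+o(|e_t|))<0$.

*Case 2: $\delta\le t\le1$.* By (10) and (L), $v_t^{(j)}=O(D^{2-j}\omega^2|e_t|)$, which is exponentially small. Subtract from $H_t$ the same expression for $\bar f_t$, which is zero. By (3),
$$H_t=v_t''+O(|v_t'|/\Delta+|v_t|/\Delta^2)=v_t''+o(\omega^2|e_t|).$$
By Step 4, using (18) when $t\to1$, this equals $-2\omega^2(\operatorname{Re}W_t+o(|e_t|))<0$.

*Case 3: $t\to0$ and $t\omega^2\to\infty$.* We have
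$$v_t^{(j)}(x)=2\operatorname{Re}\int\phi_t(x-w)F^{(j)}(w)\,dw$$
along any horizontal line in the upper half-plane. Take the line through the saddle, whose height is $\sim t\omega\gg1/\omega$.

Inside the disc of Step 5, $\Theta\to0$ on this line. So (20) and Cauchy's estimates give $F^{(j)}=(i\omega)^je_0(E+o(1))$. By (14), the part outside the disc is at most $e^{C\omega^2-c\omega^2/t}$, which is negligible. Thus (8) gives
$$v_t^{(j)}=2\operatorname{Re}\big((i\omega)^jW_t\big)+o(\omega^j|e_t|).$$
For $t\le1/2$, (3) shows that $\Psi$ is uniformly Lipschitz in $(p,q)$. Hence $H_t=v_t''+O(|v_t|+|v_t'|)<0$.

*Case 4: $t\omega^2\to\tau\in[0,\infty)$.* Here $x-\theta_j=o(\sqrt t)$, and $H_t\le f_t''+\kappa^2f_t$. We use (21). If $\tau=0$, the atom $\theta_j$ dominates and $f_t''\sim-f_t/t$. If $\tau>0$, then $f_t$ is bounded, and Poisson summation gives
$$\omega^{-2}f_t''\to2\pi\sum_{n\in\mathbb Z}\phi_\tau''(2\pi n)=-\sum_{n\in\mathbb Z}n^2e^{-n^2\tau/2}<0 .$$
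This proves the claim.

### Step 7. Conclusion

Since $X_0<X_c$, Lemma 2 applies and gives $\theta_j<\gamma(2)<\theta_{j+1}$. Therefore
$$0<2k-\Lambda(2)<2\pi+o(1).$$
This proves (i). Assume now that $k\to k_\infty$. By (22), $\Lambda(2)\equiv2k_\infty+\pi$ modulo $2\pi$. Hence, for every admissible $X_0$,
$$\Lambda(2)=2k_\infty-\pi .\tag{24}$$

Apply the argument principle to $E$ on $[X_1,X_2]\times[0,2]$, with $X_1,X_2$ admissible. The vertical sides cancel by (24). The horizontal sides cancel by (22), since $G$ is real there. So the number of interior zeros, plus half the number on the top side, is zero.

Thus $E$ has no zeros in the closed strip for $X<X_c$, and $G>0$ there. If $X_c=\infty$, then (21) holds on every bounded range of $X$. This is the second assertion of (iii). The first follows from Jensen's formula for $u$, using (9) and the bound $|u(-i\omega)|\ge e^{-C\omega^2}$, which holds because $E(i)\ne0$.

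Now suppose $\eta\to0$. The phase of $e_1$ makes a full turn while $X$ changes by $o(1)$. So (7) and (17) give $|E(X+i)|\le C$ for all real $X$.

By (19) and symmetry, $G$ extends to $|\operatorname{Im}Z|\le1$, with modulus $|E(X+i)|^2$ on the boundary. The growth bound $\Gamma$ permits the Phragmén–Lindelöf principle, so $G$ is bounded. By (22), $E$ is bounded on both edges of its strip, and hence throughout.

By (24) and the Cauchy–Riemann equations,
$$\frac d{dX}\int_0^2\log|E(X+it)|\,dt=2k_\infty-\pi\qquad(X<X_c).$$
The integral is bounded above. Letting $X\to-\infty$ gives $k_\infty\ge\pi/2$. If $X_c=\infty$, letting $X\to+\infty$ gives equality. This proves (ii). ∎

## 6. Counting the atoms

Return to the coordinates $[0,2A]$, and put $\lambda=3\pi/2$. In this section $a\to\infty$ with $a\le A$, and we pass to subsequences as needed. At each contact point used below, $\Omega\to\infty$ by Lemma 1(c).

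**Lemma 5.** $\liminf P(a)/a\ge\lambda$.

*Proof.* Fix $0<\lambda_1<\lambda_2<\lambda$. Take a smooth $q_0$ with $0\le q_0'\le\lambda_2$, equal to $0$ near $0$ and to $\lambda_1$ on $[1,\infty)$. Put $q(x)=a\,q_0(\min(x,2A-x)/a)$.

If $P(a)<\lambda_1a$, then $P-q$ has a negative minimum on $[0,2A]$. By symmetry it is attained at some $s\in[ca,A]$, and $P(s)\le\lambda_1a$. Taylor's formula gives a contact sequence with $3k=q'(s)\le\lambda_2$ and $\eta=O(\Omega/a)\to0$. This contradicts Proposition 4(ii). ∎

**Lemma 6.** For every half-line limit, $\liminf_{x\to\infty}P_\infty(x)/x<\infty$.

*Proof.* Suppose not. Let $\hat P$ be the greatest convex minorant of $P_\infty$ on $[0,\infty)$. Then $\hat P'\to\infty$.

Suppose $\hat P'(x)\le\hat P(x)^{0.35}$ at arbitrarily large points $x$ of differentiability. The tangent at $x$ lies below $P_\infty$ and touches it at some $s\ge x$. Put $\Omega^3=P_\infty(s)$. The slope $3k$ of the tangent is at most $\Omega^{1.05}$. Also $\Omega^3\le\hat P(1)+3ks$, so $s\gg\Omega^{3/2}$.

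For each such $s$, choose $A$ large enough along the subsequence defining the limit. This gives a contact sequence with $k\to\infty$, contradicting Proposition 4(i).

Hence $\hat P'\ge\hat P^{0.35}$ at almost every large $x$, so $P_\infty\ge cx^{20/13}$. Then $|Q_\infty|\le\exp(-cx^{40/39})$ for large $x$, contradicting Lemma 3. ∎

**Lemma 7.** There are points $s\le a$ with $s\sim a$ and $P(s)\le(\lambda+o(1))a$.

*Proof.* Pass to a half-line limit. By Lemma 6 and a diagonal choice, there are $s_0\to\infty$ with $s_0=o(a)$ and $P(s_0)\le C_1s_0$.

Fix $\lambda_1>\lambda$ and put $q(x)=\lambda_1x-C_1s_0^2/x$. Let $s$ minimize $P-q$ on $[s_0/4,a]$. Comparison with the value at $s_0$ gives
$$s\ge s_0/2,\qquad P(s)\le\lambda_1s+2C_1s_0=O(s).$$
So $\Delta=O(\sqrt s)$. If $s+\Delta\le a$, we have a contact sequence with $3k=q'(s)\in[\lambda_1,\lambda_1+4C_1]$, $\eta\to0$ and $X_c=\infty$. This contradicts Proposition 4(ii).

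Thus $s=a-O(\sqrt a)$ and $P(s)\le(\lambda_1+o(1))a$. Now let $\lambda_1\downarrow\lambda$. ∎

**Proof of the count and the gap formula in Theorem 1.** Let $s$ minimize $P(x)+2\lambda|x-a|$ on $[a/2,2A-a/2]$. By symmetry we may take $s\le A$. Lemmas 5 and 7 give $s\sim a$ and $\Omega^3=P(s)\sim\lambda a$. Moreover,
$$P(s+x)\ge P(s)+2\lambda\big(|s-a|-|s+x-a|\big)\qquad(|x|\le\Delta).$$

Suppose $|s-a|/\Omega\to\infty$. Then (4) holds with $k=-\pi\operatorname{sgn}(s-a)$ and $\eta=\lambda\Omega/|s-a|\to0$. If $s<a$, then also $X_c=\infty$. Either sign contradicts Proposition 4(ii). So $s-a=O(\Omega)$.

The same inequality gives (4) with $k=0$ and $\eta=1$. Proposition 4(iii) now yields two conclusions along every such sequence $(A,a)$:

- There are $O(a^{2/3})$ atoms within $a^{1/3}$ of $a$.
- If $(A-a)/a^{1/3}\to\infty$, the gaps near $a$ are $\sim2\pi(\lambda a)^{-1/3}$, and each mass is asymptotic to $f(\theta_j)$ times the gap.

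For fixed $T$, the interval $|x-A|\le TA^{1/3}$ therefore contains $O(A^{2/3})$ atoms. The interval $[0,T]$ contains $O(1)$ atoms, by Hurwitz's theorem applied to $u\to u_\infty\not\equiv0$. Letting $T\to\infty$ slowly, we get for $0<c\le1$
$$\#\{j:\theta_j\le cA\}\sim\int_0^{cA}\frac{(\lambda x)^{1/3}}{2\pi}\,dx=\frac{3\lambda^{1/3}}{8\pi}(cA)^{4/3}.$$
By symmetry, this gives $K(A)$ and the limiting distribution of the atoms. The mass formula follows once $f$ is evaluated, which we do at the end of the next section. ∎

## 7. The minimax risk and the masses

Lemmas 1 and 5 give, uniformly for $0\le x\le A$,
$$|Q(x)|\le Ce^{-cx^{2/3}},\qquad|\ell'(x)|\le C/(1+x).\tag{25}$$
Normalize by $f(0)=1$. Then $f$ and $1/f$ are polynomially bounded on $[0,A]$.

Fix one half-line limit. It satisfies the same bounds. As in Section 4, $\sqrt{f_\infty}$ equals an affine function $\psi_0$, up to an error that is $O(e^{-cx^{2/3}})$ together with its derivative.

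For positive $g$, put $q[g]=2(\log g)''+(\log g)'^2$. If $\chi=(\log g_1-\log g_2)'$, direct differentiation gives
$$g_1\big(q[g_1]-q[g_2]\big)=2(g_1\chi)'-g_1\chi^2 .\tag{26}$$

**The constant $\alpha$.** By (1), $\int f_\infty Q_\infty=\int u_\infty\,d\mu_\infty=0$. Taking $g_1=f_\infty$ and $g_2=1$ in (26) shows that $f_\infty'$ does not tend to zero. So $\psi_0$ is not constant. Define $\alpha$ by $\psi_0(x)=c(x+\alpha)$. Then
$$\ell_\infty'(x)=\frac2{x+\alpha}+O(e^{-cx^{2/3}}).$$

Next take $g_1=\phi*x_+^2$ and $g_2=f_\infty$. By Cauchy–Schwarz, $g_1q[g_1]=2g_1''-g_1'^2/g_1>0$. By (1), $\int g_1Q_\infty\le0$. Since $g_1\chi\to2\alpha$ at $+\infty$, (26) gives $\alpha>0$.

**Proof of Theorem 2.** Let $A$ be large, not necessarily in the subsequence, and put $L=(\log A)^2$. For $i,j\in\{A,\infty\}$, Fubini's theorem, (25) and Gaussian tails give
$$\int_{-\infty}^Lf_iQ_j=\int_{[0,A]}u_j\,d\mu_i+O(A^{-10}).$$
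By (1), the integral on the right is nonpositive, and it vanishes if $i=j$.

Put $\chi=\ell_A'-\ell_\infty'$, and integrate (26) over $(-\infty,L]$ with the two densities in both orders. We get
$$2f_A(L)\chi(L)+\kappa^2\int_{-\infty}^Lf_A\ge-CA^{-10},\qquad 2f_\infty(L)\chi(L)\le CA^{-10}.$$
Hence $\ell_A'(L)=2/(L+\alpha)+O(A^{-2}L^C)$.

Define $\xi(x)\in(0,2\pi/\kappa)$ by $\ell_A'=\kappa\cot(\kappa\xi/2)$. By symmetry, $\xi(A)=\pi/\kappa$. Since $\kappa\le\pi/A$, we have $\xi(L)=L+\alpha+O(A^{-2}L^C)$. The definition of $Q$ gives
$$\xi'=1-\kappa^{-2}Q\sin^2(\kappa\xi/2),\qquad\text{so}\qquad|\xi'-1|\le|Q|\,\xi^2/4.\tag{27}$$
On $[L,A]$ we have $|Q|=O(A^{-10})$. By continuity, $\xi\le2A$ there. Integrating (27) gives
$$\pi/\kappa=A+\alpha+O(A^{-2}L^C).$$
Since $\rho=1-\kappa^2$, Theorem 2 follows. It also shows that $\alpha$ does not depend on the half-line limit chosen. ∎

**Completion of Theorem 1.** Integrate (27) from $L$ in both directions, using (25). This gives $\xi(x)=x+O(1)$ on $[x_1,A]$, for a fixed large $x_1$.

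The derivative of $\ell-\log\sin^2(\kappa\xi/2)$ is $\ell'(1-\xi')=O(e^{-cx^{2/3}})$. Hence $f(x)\sim f(A)\sin^2(\pi x/2A)$, uniformly as $x\to\infty$ with $x\le A$.

Return to the normalization $\int f=1$. The range $x\le x_1$ is negligible by Lemma 1(b), so $f(A)\sim1/A$. Section 6 showed that each mass is asymptotic to $f$ times the gap. This is the stated mass formula. ∎
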